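\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\NR}{\mathcal N}
\newcommand{\RS}{\mathcal R}
\newcommand{\Bes}{\mathcal J_0}
\newcommand{\gf}{\mathfrak g}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\wt}{\widetilde}
\newcommand{\na}{\natural}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for the periodic Maxwell--Schr\"odinger system]
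{Non-uniqueness in the energy space for the three-dimensional periodic Maxwell--Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 35Q61, 35A02}
\keywords{Maxwell--Schr\"odinger system; energy space; non-uniqueness}

\begin{abstract}
We study the Maxwell--Schr\"odinger system on the torus $\T^3$. On $\R^3$, Bejenaru and Tataru (2009) proved that this system is globally well-posed in the energy space. We show that the periodic analogue of their theorem is false: there are arbitrarily small initial data with two distinct solutions, both continuous in the energy space and both conserving charge and energy. The proof constructs a chain of wave packets, moving at the speed of light, which carries one bit of information down from infinite frequency in arbitrarily short time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the Maxwell--Schr\"odinger system in the Coulomb gauge on $\T^3=(\R/2\pi\Z)^3$:
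\begin{equation}\label{MS}
\begin{cases}
i\dt u+\Delta_Au=\phi u,\\
\Box A=\PP J(u,A),\qquad \operatorname{div}A=0,\\
(u,A,\dt A)|_{t=0}=(u_0,A_0,A_1).
\end{cases}
\end{equation}
Here $\Delta_A=(\nabla-iA)^2$, $\Box=\dt^2-\Delta$, and $J(u,A)=2\Im(\bar u(\nabla-iA)u)$. The operator $\PP$ is the orthogonal projection onto divergence-free fields, and $\phi=(-\Delta)^{-1}|u|^2$ with the zero mode omitted. The system formally conserves the charge $\|u\|_{L^2}^2$ and the energy
\[
\int_{\T^3}|(\nabla-iA)u|^2+\tfrac12\big(|\dt A|^2+|\nabla A|^2+|\nabla\phi|^2\big)\,dx.
\]
Our aim is to decide whether \eqref{MS} is well-posed in the energy space $\HH$, which consists of the triples in $H^1\times H^1\times L^2$ whose last two entries are divergence-free.

On $\R^3$ the answer is known. Local solutions of high regularity were obtained by Nakamitsu and Tsutsumi \cite{NT}. Guo, Nakamitsu, and Strauss \cite{GNS} constructed global weak solutions of finite energy, without uniqueness. Nakamura and Wada \cite{NW} proved global existence and uniqueness above the energy space, down to $u_0\in H^{11/8}$. Finally, Bejenaru and Tataru \cite{BT} proved global well-posedness in the energy space: each datum of finite energy has a solution which is the unique strong limit of regular solutions, and this solution depends continuously on the datum.

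The proof in \cite{BT} relies on local energy decay for the Schr\"odinger flow, which fails on compact domains. Weak solutions still exist there (see \cite{MCHL} for bounded domains), but to our knowledge well-posedness in $\HH$ on $\T^3$ has been neither proved nor disproved. The problem is energy-subcritical and the energy is positive. Nevertheless, uniqueness fails.

\begin{theorem}\label{THM}
Given $m_0\ge2$, there is $\delta>0$ with the following property. There are data $U_0\in\HH$, of arbitrarily small norm in $H^{1+\delta}\times C^{m_0}\times C^{m_0}$, for which \eqref{MS} has two solutions with $(u,A,\dt A)\in C([0,1];\HH)$. Both conserve the charge and the energy, and they do not coincide on any interval $[0,T]$, $T>0$.

Moreover, $U_0$ is the limit, in the same norm, of a sequence of smooth data such that no sequence of corresponding solutions converges in $C([0,T];\HH)$ for any $T>0$.
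\end{theorem}

By the second assertion, well-posedness in $\HH$ cannot be recovered by requiring solutions to lie in an auxiliary space.

A \emph{weak solution of size $E$} on $[0,T]$ is a distributional solution for which $(u,A,\dt A)$ is weakly continuous in $\HH$, with norm at most $E$. Theorem~\ref{THM} will follow by compactness from the next proposition.

\begin{proposition}\label{PROP}
Given $m_0\ge2$, there are $\delta>0$, arbitrarily small $U_0\in H^{1+\delta}\times C^{m_0}\times C^{m_0}$, smooth data $U^{n,0},U^{n,1}\in\HH$ tending to $U_0$ in this space, times $t_j\searrow0$, and functions $\Psi_j\in C^\infty(\T^3)$ such that the following holds. For all $E,T>0$ there is $j_0$ such that every weak solution of size $E$ on $[0,T]$ with data $U^{n,\iota}$, $\iota\in\{0,1\}$, satisfies
\begin{equation}\label{bit}
\Big|\,|\langle u(2t_j),\Psi_j\rangle|^2-2\iota\,\Big|\le\tfrac1{10}\qquad\text{for } j_0\le j<n.
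\end{equation}
\end{proposition}

Let us describe the mechanism. We take $u\approx\sum_kc_kN_k^{-1}e^{i(N_kx_1-N_k^2t)}w_k(t,x_2,x_3)$. A field $A=(a(t,x_2,x_3),0,0)$ acts on $w_k$ as the potential $-2N_ka$. Hence a free wave of tiny energy can confine $w_k$ to a narrow well moving at the speed of light. The field generated by such a packet does not disperse, but accumulates behind it. We place $w_j$ just behind $w_{j+1}$. Two short pulses then convert the phase that this field imprints on $w_j$ into a change of the density $|w_j|^2$. Thus packet $j$ copies the state of packet $j+1$ at time about $t_j$.

The main difficulty is to control an arbitrary weak solution near this chain with errors much smaller than $N_j^{-1}$. We do so by a finite iteration, in which the error in the field is split into an $x_1$-independent part, a nearly resonant part, and a non-resonant part. See Section~\ref{SEC:proof}.

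\begin{remark}
(i) The packets wind around a closed geodesic, so they stay in their wells although their velocity in $x_1$ is $2N_k$. This is the behavior that local energy decay excludes on $\R^3$.

\smallskip\noindent
(ii) Non-uniqueness through a cascade from infinite frequency was obtained by Christ \cite{Ch} for the nonlinear Schr\"odinger equation in negative Sobolev spaces, and by Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations. Here only information descends, and each packet essentially keeps its charge. Assembling a solution from a chain of gates is in the spirit of Tao \cite{Tao}, and the use of two pulses to read a phase is Ramsey's method \cite{Ra}. The division into non-resonant and nearly orthogonal frequencies, which we make in Lemma~\ref{LEM:res}, was used by Liu and Oh \cite{LO} for the quadratic Schr\"odinger equation on $\T^2$.

\smallskip\noindent
(iii) Our $\delta$ is very small. We do not determine the regularity threshold for uniqueness.
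\end{remark}

\section{Notations and preliminary lemmas}

\subsection{Notations}
We write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$, and denote by $F^\flat$ the average of $F$ in $x_1$. For $x'\in\T^2$ we use the moving coordinates
\[ s=x_2-t,\qquad y=x_3. \]
The operators $P_\lambda$ and $P_{\le\lambda}$ are smooth Littlewood--Paley projectors, while $P_S$ is the sharp projector onto $S\subset\Z^3$. By $\Box^{-1}F$ we mean the solution of $\Box b=F$ with zero data at $t=0$. Mixed norms are written $L^qL^r=L^q_tL^r_x$. The letter $\nu$ denotes a small positive exponent, and $O(h^\infty)$ means $O(h^m)$ for every $m$.

\subsection{Wave equation with integrable sources}
We recall the Strichartz estimates \cite{GV}. For $d=2,3$, $2\le r<\infty$, and $\frac2q+\frac{d-1}r=\frac{d-1}2$, we have
\begin{equation}\label{Str}
\|e^{it|\nabla|}P_\lambda f\|_{L^qL^r}\les\lambda^{\frac d2-\frac dr-\frac1q}\|f\|_{L^2},
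\end{equation}
together with the corresponding retarded estimates. By finite speed of propagation, they hold on $[0,1]\times\T^d$.

\begin{lemma}\label{LEM:wave}
Let $b=\Box^{-1}F$ on $[0,T]\times\T^d$, where $T\le1$.

\noindent\textup{(i)} If $d=3$, $2\le r<\infty$, and $\nu>0$, then
\[
\|P_\lambda b\|_{L^\infty L^2}+\lambda^{-1}\|P_\lambda\dt b\|_{L^\infty L^2}+\lambda^{\frac2r-1}\|P_\lambda b\|_{L^2L^r}\les T^{\frac12}\lambda^\nu\|P_\lambda F\|_{L^\infty L^1}.
\]
\textup{(ii)} If $d=2$, then $\|b\|_{L^\infty H^{1/5}}+\|\nabla_{t,x}b\|_{L^\infty H^{-4/5}}\les T^{\frac34}\|F\|_{L^\infty L^1}$.

\noindent\textup{(iii)} If $d=2$ and $b=\sum_{\eta\in\Z}b_\eta(t,s)e^{i\eta y}$, then
\begin{equation}\label{KG}
b_\eta(t,s)=\frac12\int_0^t\!\int_0^{2(t-t')}\Bes\Big(\eta\sqrt{z(2(t-t')-z)}\Big)F_\eta(t',s+z)\,dz\,dt',
\end{equation}
where $\Bes$ is the Bessel function of order zero. For each $s$, the function $b_\eta(\cdot,s)$ is $O(T\|F_\eta\|_{L^\infty L^1})$, and its total variation is $O\big(T(1+T|\eta|)^{1/2}\|F_\eta\|_{L^\infty L^1}\big)$.
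\end{lemma}

\begin{proof}
The dual of \eqref{Str} and Bernstein's inequality give
\[
\|P_\lambda b\|_{L^\infty L^2}+\lambda^{-1}\|P_\lambda\dt b\|_{L^\infty L^2}\les\lambda^{\frac d2-1-\frac1q}T^{1-\frac1q}\|P_\lambda F\|_{L^\infty L^1}.
\]
Take $q$ close to $2$ for (i), using the retarded estimate for the last term, and $q=\frac92$ for (ii). Formula \eqref{KG} is Duhamel's formula for the one-dimensional Klein--Gordon equation of mass $|\eta|$. For fixed $(t',z)$ the argument of $\Bes$ is monotone in $t$. The bounds therefore follow from $|\Bes|\le1$ and $|\Bes'(r)|\les(1+|r|)^{-1/2}$.
\end{proof}

By \eqref{KG}, a source supported in $\{s\le s_0\}$ does not influence $\{s>s_0\}$ until its field has gone around the torus. We refer to this fact as \emph{causality}.

\begin{lemma}\label{LEM:weak}
\textup{(i)} Each datum in $\HH$ has a weak solution on $[0,1]$, whose size is bounded in terms of the norm of the datum.

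\noindent\textup{(ii)} A sequence of weak solutions of size $E$ has a subsequence for which $(u,A,\dt A)$ converges in $C([0,T];L^2\times L^2\times H^{-1})$ to a weak solution.

\noindent\textup{(iii)} For $T\le1$ and $r<\infty$, a weak solution of size $E$ satisfies $\|A\|_{L^2L^r}\les_{E,r}1$.
\end{lemma}

\begin{proof}
Part (ii) follows from the Arzel\`a--Ascoli theorem, since strong convergence of $(u,A)$ in $L^4$ allows us to pass to the limit in the equations. For (i), apply this argument to the Fourier--Galerkin truncations. They conserve charge and energy, and these quantities control the $\HH$-norm on $[0,1]$, since the mean of $A$ grows at most linearly. For (iii), note that $J$ and
\[ \operatorname{curl}J=2\Im(\nabla\bar u\times\nabla u)-2\operatorname{curl}(A|u|^2) \]
are bounded in $L^1$. Hence $\|P_\lambda\PP J\|_{L^1}\les\lambda^{-1}$, and we apply Lemma~\ref{LEM:wave}\,(i) and \eqref{Str}.
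\end{proof}

\subsection{Nearly resonant frequencies}
For a large integer $N$, let $\Omega(\xi)=\xi\cdot(\xi+2Ne_1)$ and $D=N^{1/40}$. We split $\{\xi\in\Z^3:\xi_1\ne0\}$ into
\[
\NR=\{\xi_1\neq0,\ |\Omega(\xi)|\ge D|\xi|\}\qquad\text{and}\qquad\RS=\{\xi_1\ne0,\ |\Omega(\xi)|<D|\xi|\}.
\]

\begin{lemma}\label{LEM:res}
We have $\sum_{\xi\in\NR}\Omega(\xi)^{-2}\les D^{-1}\log N$. Moreover, on $[0,1]\times\T^3$,
\[ \|P_\RS\Box^{-1}F\|_{L^\infty L^2}\les N^{-\frac1{80}}\|F\|_{L^\infty L^1}. \]
\end{lemma}

\begin{proof}
If $|\xi|\sim\lambda\le N/4$ and $\xi'$ is fixed, consecutive values of $\Omega$ differ by $\ges N$. Such a dyadic block contributes $\les\lambda^2((D\lambda)^{-2}+(ND\lambda)^{-1})\les D^{-1}$ to the sum. On the rest of $\NR$ we have $|\Omega|\ges DN$. The set $\{|\Omega|\le\lambda N\}$ contains $O(\lambda N^2)$ lattice points for $1\le\lambda\le N$, and $O((\lambda N)^{3/2})$ for $\lambda\ge N$. Summing over dyadic $\lambda\ges D$ gives the first claim.

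For the second claim, let $\|F\|_{L^\infty L^1}=1$. On $\RS$ we have $N^{1/2}\les|\xi|\le3N$ and $\big||\xi+Ne_1|-N\big|\le3D$.

\smallskip\noindent
$\bullet$ \textbf{Case 1:} $|\xi|\le N^{19/20}$.
For $|\xi|\sim\lambda$ there are $O(\lambda^2/N)$ possible values of $\xi_1$. For each of them, $\xi'$ lies in an annulus containing $O(D\lambda)$ lattice points. The Fourier coefficients of $\Box^{-1}F$ are $O(|\xi|^{-1})$. Hence this range contributes $O(DN^{-1/20})=O(N^{-1/40})$ to the square of the norm.

\smallskip\noindent
$\bullet$ \textbf{Case 2:} $|\xi|>N^{19/20}$.
Fix, for the rest of the paper, an even $\zeta\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. Set
\[
\mathfrak m(\xi)=\zeta\Big(\frac{|\xi+Ne_1|-N}{6D}\Big)\big(1-\zeta(|\xi|)\big),\qquad
\mathcal K(t,x)=\int_{\R^3}\mathfrak m(\xi)e^{i(t|\xi|+x\cdot\xi)}d\xi.
\]
We claim that $|\mathcal K|\les DN^{11/6}|t|^{-1/2}$ for $|t|\le1$. Removing the factor $1-\zeta(|\xi|)$ changes $\mathcal K$ by $O(1)$. On the sphere $|\xi+Ne_1|=\rho$, use $r=|\xi|$ as a coordinate, so that $\xi_1=(\rho^2-N^2-r^2)/(2N)$. The integral over this sphere is
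\[
\frac{2\pi\rho}N\int re^{i(tr+x_1\xi_1)}\Bes(|x'||\xi'|)\,dr.
\]
If $|x'|\ge N^{-2/3}$, it is $O(N^{11/6})$, because $|\Bes(z)|\les|z|^{-1/2}$. Otherwise, the amplitude $r\Bes(|x'||\xi'|)$ has supremum and total variation $O(N^{4/3})$. The phase is a quadratic polynomial in $r/N\in[0,3]$ with linear coefficient $Nt$. Van der Corput's lemma then gives the bound $N^{4/3}\cdot N(N|t|)^{-1/2}$, which proves the claim.

Integration by parts also gives $|\mathcal K|\les DN^2(1+|x|)^{-m}$ for all $m$. By Poisson summation,
\[
\Big|\sum_{\xi\in\Z^3}\mathfrak m(\xi)e^{i(t|\xi|+x\cdot\xi)}\Big|\les DN^{\frac{11}6+\frac1{100}}|t|^{-\frac12}.
\]
Expanding the square, we obtain $\sum_\xi\mathfrak m(\xi)\big|\int_0^te^{\pm it'|\xi|}\widehat F(t',\xi)dt'\big|^2\les DN^{\frac{11}6+\frac1{100}}$. Since $\mathfrak m=1$ on $\RS$ and $|\xi|^{-2}\le N^{-19/10}$, this range also contributes $O(DN^{-1/20})$.
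\end{proof}

\subsection{Schr\"odinger equation in a steep well}
Throughout, $L=10^7$.

\begin{lemma}\label{LEM:reg}
Let $\Lambda\ge\kappa\ge1$ and $V(\sigma)=\kappa^2(\kappa\sigma)^{2L}$. Let $B,W$ be bounded, continuous, real functions of $(t,\sigma,y)\in[0,1]\times\R\times\T$ such that $|B|\les1$, $|\nabla^mB|\les\Lambda^{m-1}$, and $|\nabla^mW|\les\Lambda^m$ for all $m\ge1$. Let $w$ solve
\[ i\dt w=\big(-\partial_\sigma^2-(\partial_y-iB)^2+V+W\big)w. \]
If the bounds $\|w\|_{H^m}+\|V^{m/2}w\|_{L^2}\les\Lambda^m$, $m\ge0$, hold at $t=0$, then they hold for $0\le t\le1$.
\end{lemma}

\begin{proof}
Let $\wt V=V+\kappa^2$, $\mathcal A=-\Delta+\wt V$, and $X_m=\|\mathcal A^{m/2}w\|_{L^2}$. Since $|\partial_\sigma^l\wt V|\les\kappa^l\wt V$, integration by parts and induction give the usual elliptic equivalence
\[ X_m\sim\sum_{l+l'\le m}\|\wt V^{l/2}\nabla^{l'}w\|_{L^2}\sim\|w\|_{H^m}+\|\wt V^{m/2}w\|_{L^2}, \]
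uniformly in $\kappa$ by scaling. Let $m$ be even. The commutator $[\mathcal A^{m/2},W]w$ is a sum of terms in which $\nabla^lW$, $l\ge1$, multiplies a function of norm $O(X_{m-l})$. The same holds with $B$, $\partial_yB$, or $B^2$ in place of $W$, and $\partial_y$ commutes with $\mathcal A$. Hence
\[ \dt X_m\les\sum_{l=1}^m\big(\Lambda^lX_{m-l}+\Lambda^{l-1}X_{m+1-l}\big)\les X_m+\Lambda^mX_0 \]
by interpolation. Since $X_0$ is conserved, Gronwall's inequality concludes the proof.
\end{proof}

\section{Construction of the initial data}\label{SEC:data}

\subsection{Parameters}
Let $P$ be sufficiently large in terms of $L$ and $m_0$. Let $t_1$ be sufficiently small in terms of $P$, and set $t_{k+1}=t_k^{1+1/(1000P)}$. In particular, $t_{k+1}\le t_k/100$. To the \emph{level} $k$ we attach
\begin{gather*}
N_k=\lceil t_k^{-P}\rceil,\qquad R_k=t_k^{-1/1000},\qquad c_k=R_k^{-1/20},\qquad\alpha_k=R_k^{-1/10},\\
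\ell_k=t_k^{13/2},\qquad\kappa_k=t_k^{-7},\qquad K_k=t_k^{-2}R_k^4,\qquad d_k=t_k^5.
\end{gather*}
Note that $N_{k+1}/N_k\sim R_k$, whereas $t_k/t_{k+1}=R_k^{1/P}$.

At level $k$ we write $\sigma=s+\ell_k$ and work in the slab $S_k=\{|\sigma|\le\ell_k/2\}$. The slabs are disjoint, and $S_{k+1}$ lies ahead of $S_k$. Let $\zeta_k=\zeta(4\sigma/\ell_k)$ and $\wt\zeta_k=\zeta(2\sigma/\ell_k)$. Functions of $x_2$ with small support are extended periodically.

Fix $U,Y\in C^\infty(\T;\R)$ such that $U=y^2$ and $Y=y$ for $|y|\le1$, with $U$ even and positive away from $0$. Let $V_k=\kappa_k^2(\kappa_k\sigma)^{2L}$ and
\[
H_k=H_k^\sigma+H_k^y,\qquad H_k^\sigma=-\partial_\sigma^2+V_k\ \text{ on }\R,\qquad H_k^y=-\partial_y^2+K_k^4U\ \text{ on }\T.
\]
The normalized ground state of $H_k^\sigma$ is $\psi_k=\kappa_k^{1/2}\psi(\kappa_k\sigma)$ for a fixed Schwartz function $\psi$, and the gap above it is $\sim\kappa_k^2$. By the harmonic approximation \cite[Chapter 4]{DS}, the lowest eigenvalues of $H_k^y$ are $(2\mu+1)K_k^2+O(t_k^\infty)$, $\mu=0,1,2,3$. The real normalized eigenfunctions $\chi_{k,\mu}$ have parity $(-1)^\mu$, and agree with the Hermite functions at scale $K_k^{-1}$ up to $O(t_k^\infty)$ in each $C^m$. Let $\Phi_{k,\mu}=\psi_k\chi_{k,\mu}$, so that $H_k\Phi_{k,\mu}=E_{k,\mu}\Phi_{k,\mu}$.

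Set $D_k=\chi_{k,1}^2-\chi_{k,0}^2$. Up to negligible errors, its Fourier transform is $-\frac{\eta^2}{2K_k^2}e^{-\eta^2/(4K_k^2)}$. Hence
\begin{equation}\label{Gamma}
\Gamma_k:=\int_\T D_kD_{k+1}\,dy\sim K_k^3K_{k+1}^{-2}=K_kR_k^{O(1/P)}.
\end{equation}
Let $\gf_k=2c_{k+1}^2N_k/N_{k+1}$ and
\begin{equation}\label{omega}
\omega_k=E_{k,1}-E_{k,0}-t_k\int_\T D_k\big(c_k^2\chi_{k,0}^2+\gf_k\chi_{k+1,0}^2\big)dy\sim K_k^2.
\end{equation}
Let $\tau_k$ be the smallest multiple of $2\pi/\omega_k$ exceeding $\pi/(2\gf_k\alpha_{k+1}^2\Gamma_kt_k)$. Then
\begin{equation}\label{tau}
\omega_k\tau_k\in2\pi\Z,\qquad\gf_k\alpha_{k+1}^2\Gamma_kt_k\tau_k\to\frac\pi2,\qquad\tau_k\sim t_kR_k^{-\frac{27}{10}+O(1/P)}.
\end{equation}

\subsection{The data}
Fix $f\in C_c^\infty((0,1);\R)$ with integral one. The two pulses of level $k$ are given by
\[ f_k(t)=\frac{\alpha_k}{d_k}\Big[f\Big(\frac{t-t_k}{d_k}\Big)-f\Big(\frac{t-t_k-\tau_k}{d_k}\Big)\Big]. \]
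Define $a_k(t,x')$ by
\begin{equation}\label{ak}
\begin{split}
-2N_ka_k&=\wt\zeta_k(V_k+K_k^4U)-K_kf_k(t+\tfrac s2)Y+r_k,\\
r_k&=\Box^{-1}\big(\wt\zeta_kK_k^4U''-K_kf_k(t+\tfrac s2)Y''\big).
\end{split}
\end{equation}
Since $t+\frac s2=\frac12(t+x_2)$, we have $\Box a_k=0$. For $t\le\frac12$, Lemma~\ref{LEM:wave}\,(iii) and finite speed of propagation give
\begin{equation}\label{rk}
|r_k|\les t\ell_kK_k^4+tK_k\mathbf 1_{|y|\ge1/2}.
\end{equation}
The energy inequality and Sobolev embedding give the crude bounds
\begin{equation}\label{crude}
|\nabla^mr_k|+|\nabla^m(K_kf_k(t+\tfrac s2)Y)|\les t_k^{-22-7m},\qquad\|(a_k,\dt a_k)\|_{C^m}\les t_k^{P-L-30-7m}.
\end{equation}

Let $U_0$ consist of the Cauchy data of the field $(\sum_ka_k,0,0)$ together with
\[
u_0=\sum_k\frac{c_k}{N_k}e^{iN_kx_1+i\sigma/2}\,w_k^0,\qquad w_k^0=\zeta(16\sigma/\ell_k)\Phi_{k,0}.
\]
We obtain $U^{n,\iota}$ by keeping only the levels $k\le n$ and replacing $f_n$ by $2\iota\,\alpha_nd_n^{-1}f((t-t_n)/d_n)$. The $k$th term of $u_0$ has $H^{1+\delta}$-norm $O(c_kN_k^\delta)$, and we take $\delta=1/(40000P)$. Together with \eqref{crude}, this gives the convergence asserted in Proposition~\ref{PROP}, and the smallness as $t_1\to0$. Lastly, set
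\[
\Psi_k=\frac{N_k}{2\pi c_k\alpha_k}e^{iN_kx_1+i\sigma/2}\zeta_k\Phi_{k,1}\Big|_{t=2t_k},\qquad p_k=|\langle u(2t_k),\Psi_k\rangle|^2.
\]

\section{Proof of Proposition \ref{PROP}}\label{SEC:proof}

Let $(u,A)$ be a weak solution of size $E$ with data $U^{n,\iota}$. Fix a large $j<n$, write $h=t_j$ and $R=R_j$, and work on the time interval $[0,2h]$. Implicit constants may depend on $E$, $P$, and the number of derivatives, but not on $j$, $n$, or the solution. The same uniformity applies to $o(1)$ as $j\to\infty$. We shall prove that
\begin{equation}\label{rec}
p_j=1-\cos\big(\tfrac\pi2p_{j+1}\big)+o(1),\qquad\text{and}\qquad p_{j+1}=2\iota+o(1)\ \text{ if } j+1=n.
\end{equation}
The map $p\mapsto1-\cos(\pi p/2)$ sends the $\frac1{10}$-neighborhood of each of the points $0$ and $2$ into the $\frac1{50}$-neighborhood of the same point. Thus \eqref{rec} implies \eqref{bit} by downward induction on $j$.

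\subsection{Reduction to a two-dimensional system}
We call a level $k\le j+1$ \emph{low} if $t_k\ge h^{1/2000}$, and \emph{high} otherwise. Put $h_k=t_k$ for low $k$ and $h_k=h$ for high $k$, and let
\[ \Lambda_k=h_k^{-1000},\qquad M=h^{-300}. \]
Since $P$ is large, $N_k\ge\Lambda_k^{1000}$. Split the free wave with the Cauchy data of $A$ as $A^{\rm lin}+A^{\rm rem}$, where $A^{\rm lin}$ contains the $a_l$ with $t_l\ge h^{6/5}$. By \eqref{crude}, $|A^{\rm rem}|\les hN_{j+2}^{-1}$.

A family $(J_k,\rho_k)_{k\le j+1}$ of $x_1$-independent vector fields and functions is \emph{admissible} if $(J_k,\rho_k)$ is supported in $S_k$ and, for all real $m\ge1$,
\begin{equation}\label{adm}
\|(J_k,\rho_k)\|_{L^\infty L^1}\les N_k^{-1},\qquad\|(J_k,\rho_k)\|_{L^\infty H^m}\les N_k^{-1}h_k^{-90}\Lambda_k^{m-1}.
\end{equation}
It has \emph{accuracy} $\eps$ if $J(u,A)-\sum J_k$ is the sum of a gradient and a field $G$ such that
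\[ \|G\|_{L^\infty L^1}+\big\||u|^2-\textstyle\sum\rho_k\big\|_{L^\infty L^1}\les\eps. \]
The zero family has accuracy $1$.

\begin{lemma}\label{LEM:iter}
If there is an admissible family of accuracy $\eps\in[N_{j+2}^{-1},1]$, then there is one of accuracy $\eps'=\max(h^{1/5}\eps,N_{j+2}^{-1})$.
\end{lemma}

\begin{proof}
Set
\[
A^\na=A^{\rm lin}+\Box^{-1}\PP\textstyle\sum J_l,\qquad\phi^\na=(-\Delta)^{-1}\sum\rho_l,\qquad b=\Box^{-1}\PP G,
\]
so that $A=A^\na+b+A^{\rm rem}$. The field $A^\na$ is bounded, and $(b,\dt b)$ is bounded in $H^1\times L^2$. We use the latter bound at frequencies above $(h\eps)^{-2}$, and Lemma~\ref{LEM:wave}\,(i) below. For some $\nu=\nu(P)>0$, this gives
\begin{equation}\label{b}
\|b\|_{L^\infty H^\nu}+\|\dt b\|_{L^\infty H^{\nu-1}}\les h^{\frac13}\eps.
\end{equation}
Also, $\|\phi-\phi^\na\|_{L^\infty L^2}\les\eps$. Note that $\PP$ does not change the first component of an $x_1$-independent field. In particular, $b_1^\flat=\Box^{-1}G_1^\flat$.

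We construct an approximate packet $v_k$ for each $k\le j+1$ with $N_k\eps\le h^{-1/4}$. For the other levels we put $v_k=0$.

\medskip\noindent
\textbf{Step 1: the potentials on $S_k$.}
Define
\begin{align*}
\FF_k&=\sum_{l\le n,\ t_l\ge h^{6/5}}\frac{N_k}{N_l}\big(r_l-K_lf_l(t+\tfrac s2)Y\big),\\
\WW_k&=\begin{cases}-2N_k\Box^{-1}\big(\sum_{l\ge k}J_{l,1}+P_{\le M}G_1^\flat\big)&\text{for high }k,\\-2N_k\Box^{-1}J_{k,1}&\text{for low }k.\end{cases}
\end{align*}
By causality, the currents and wells of the levels $l<k$ do not contribute to $A_1^\na$ on $S_k$. The pulses of the levels $l<j$ have not yet reached any slab. If $k$ is low, then $\ell_k\gg h$, so no wave of a level $l>k$ reaches $S_k$ either. Therefore, on $S_k$,
\begin{equation}\label{pot}
-2N_k\big(A_1^\na+\mathbf 1_{k\text{ high}}P_{\le M}b_1^\flat\big)=\wt\zeta_k(V_k+K_k^4U)+\FF_k+\WW_k.
\end{equation}
The same remarks, together with \eqref{crude}, \eqref{adm}, and Bernstein's inequality, give on $S_k$
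\begin{equation}\label{FW}
|\nabla^m\FF_k|\les h_k^{-30-9m},\qquad|\nabla^m\WW_k|\les h_k^{-700}\Lambda_k^{\max(m-1,0)}.
\end{equation}
In addition, $\|\Box\WW_k\|_{L^\infty L^1}\les h_k^{-1}$. Next, we claim that on $S_k$,
\begin{equation}\label{small}
|\nabla^mA_1^\na|+h^{-2}|\nabla^m(A_2^\na,A_3^\na)|+|\nabla^m\dt(A_2^\na,A_3^\na)|+|\nabla^m\phi^\na|\les\Lambda_k^{\max(m-10,0)}.
\end{equation}
The contribution of $A^{\rm lin}$ is controlled by \eqref{crude}. By \eqref{adm}, $\|(J_l,\rho_l)\|_{H^{m+2}}\les t_l\Lambda_l^{\max(m-10,0)}$, which handles all $l$ with $\Lambda_l\le\Lambda_k$. In the remaining case, $k$ is low and $l>k$. Then $h^{-2}\Box^{-1}J_l$, $\dt\Box^{-1}J_l$, and $\rho_l$ are $O(N_l^{-1})$ in $H^{-2}$, and are supported at distance $\ges\ell_k$ from $S_k$. The kernels of $\PP$ and $\Delta^{-1}$ are smooth off the diagonal, so the contribution is $O(N_l^{-1}\ell_k^{-5-m})$. This proves \eqref{small}.

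We now remove $A_2^\na$ and the motion of the slab by a gauge transformation. In the coordinates $(t,\sigma,y)$ on $S_k$, let
\[
X_k=\frac\sigma2+\int_0^\sigma A_2^\na\,d\sigma',\qquad B_k=A_3^\na-\partial_yX_k,\qquad Q_k=(A_1^\na)^2+\phi^\na+(\dt-\partial_\sigma)X_k+\frac14.
\]
We redefine $B_k$ and $Q_k$, for all $\sigma\in\R$, by evaluating them at $\sigma\wt\zeta_k(\sigma)$. This does not change them on the support of $\zeta_k$. By \eqref{small},
\begin{equation}\label{BQ}
|B_k|+|\nabla B_k|\les h^2,\qquad|\dt B_k|+|Q_k|+|\nabla Q_k|\les1.
\end{equation}
Let $w_k$ be the solution on $\R\times\T$ of the linear problem
\begin{equation}\label{wk}
i\dt w_k=\big(-\partial_\sigma^2-(\partial_y-iB_k)^2+V_k+K_k^4U+Q_k+\wt\zeta_k(\FF_k+\WW_k)\big)w_k,\qquad w_k(0)=w_k^0.
\end{equation}

\medskip\noindent
\textbf{Step 2: bounds on $w_k$.}
By \eqref{FW} and \eqref{small}, Lemma~\ref{LEM:reg} applies and yields
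\begin{equation}\label{high}
\|w_k\|_{H^m}+\|V_k^{m/2}w_k\|_{L^2}\les\Lambda_k^m,\qquad m\ge0.
\end{equation}
The $H^1$-norm is much smaller. Let $\mathcal X=\sup_t\|w_k\|_{H^1}$ and
\[ \mathcal E=\int|\partial_\sigma w_k|^2+|(\partial_y-iB_k)w_k|^2+(V_k+\wt\zeta_k\WW_k)|w_k|^2. \]
The potentials omitted from $\mathcal E$ have gradient $O(h_k^{-39})$. The two-dimensional embedding $W^{1,5/3}\subset H^{4/5}$ and the bound $\|w_k\|_{L^{10}}\les\mathcal X^{4/5}$ give $\|\wt\zeta_k|w_k|^2\|_{H^{4/5}}\les\mathcal X^{4/5}(\mathcal X+\ell_k^{-1})$. By Lemma~\ref{LEM:wave}\,(ii) and \eqref{BQ}, it follows that
\[
|\dt\mathcal E|+\Big|\int\wt\zeta_k\WW_k|w_k|^2\Big|\les h_k^{-39}\mathcal X+h_k^{-1}\mathcal X^{\frac45}(\mathcal X+\ell_k^{-1}).
\]
Since $\mathcal E(0)\les\kappa_k^2$, we get $\mathcal X\les h_k^{-39}$. Interpolation with \eqref{high} of sufficiently high order gives
\begin{equation}\label{low}
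\|\zeta_kw_k\|_{H^m}\les h_k^{-41}\Lambda_k^{m-1}\quad(m\ge1),\qquad\|\zeta_kw_k\|_{L^\infty}\les h_k^{-42}.
\end{equation}

Next, we show that
\begin{equation}\label{tail}
\|w_k\|_{H^1(|\sigma|\ge\ell_k/8)}=O(h^\infty).
\end{equation}
By \eqref{high} and interpolation, it is enough to bound the $L^2$-norm. If $k$ is high, then $V_k\ges t_k^{-L}\ge h^{-1}\Lambda_k^2$ in this region, and \eqref{high} gives the claim. Suppose that $k$ is low. Let $\vartheta,\wt\vartheta$ be cutoffs in $\sigma$ at scale $\ell_k$ which vanish for $|\sigma|\le\ell_k/16$, with $\wt\vartheta=1$ on the support of $\vartheta$. Splitting at frequency $h^{-1/10}\Lambda_k$ and using \eqref{high}, we have
\[
\dt\|\vartheta w_k\|_{L^2}\les\ell_k^{-1}\|\partial_\sigma(\wt\vartheta w_k)\|_{L^2}+\ell_k^{-2}\|\wt\vartheta w_k\|_{L^2}\les h^{-\frac23}\|\wt\vartheta w_k\|_{L^2}+O(h^\infty).
\]
Since $\vartheta w_k^0=0$, integration in time gains a factor $h^{1/3}$. Iterating over nested cutoffs proves \eqref{tail}.

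We now define
\[ v_k=\frac{c_k}{N_k}e^{i(N_kx_1-N_k^2t+X_k)}\zeta_kw_k. \]
At $t=0$, this is the $k$th term of $u_0$. By \eqref{pot}, \eqref{wk}, and \eqref{tail},
\begin{equation}\label{vk}
(i\dt+\Delta_{A^\na}-\phi^\na)v_k=-2N_k\mathbf 1_{k\text{ high}}(P_{\le M}b_1^\flat)v_k+O_{L^2}(h^\infty).
\end{equation}
Here and in Step 3, $\dt$ is taken at fixed $x$. By \eqref{low}, $N_k|v_k|\les h_k^{-42}$ and $N_k|\nabla_{x'}v_k|\les\Lambda_k^2$.

\medskip\noindent
\textbf{Step 3: comparison with $u$.}
Let $\LL=i\dt+\Delta_A-\phi$. Then $\LL v_k$ is the sum of \eqref{vk} and
\[ -2i(A-A^\na)\cdot\nabla v_k-(A+A^\na)\cdot(A-A^\na)v_k-(\phi-\phi^\na)v_k. \]
By Lemma~\ref{LEM:weak}\,(iii), multiplication by $A$ maps $L^\infty H^\nu$ boundedly to $L^1L^2$. If $k$ is low, then $\|v_k\|_{W^{1,\infty}}\les h^{-1/40}$, and \eqref{b} gives $\|\LL v_k\|_{L^1L^2}\les h^{1/4}\eps$. In this case we set $q_k=0$.

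If $k$ is high, the same argument gives
\[ \LL v_k=2N_k(b_1-P_{\le M}b_1^\flat)v_k+O_{L^1L^2}(h^{\frac13}\eps), \]
and in particular $\|\LL v_k\|_{L^1L^2}\les h^{-42}\eps$. We divide the frequencies $\xi$ of $b_1$ into three sets, with $N=N_k$ in Lemma~\ref{LEM:res}.

\smallskip\noindent
$\bullet$ \textbf{Case 1:} $\xi_1=0$.
By Lemma~\ref{LEM:wave}\,(ii), the contribution is $O(M^{-1/5}h^{-42}\eps)=O(h\eps)$.

\smallskip\noindent
$\bullet$ \textbf{Case 2:} $\xi\in\RS$.
By Lemma~\ref{LEM:res}, the contribution is $O(N_k^{-1/80}h^{-42}\eps)=O(h\eps)$.

\smallskip\noindent
$\bullet$ \textbf{Case 3:} $\xi\in\NR$.
We remove this part by a corrector. Let $q_k=2\Omega(-i\nabla)^{-1}P_\NR b_1$, so that $(\Delta+2iN_k\partial_1)q_k=-2P_\NR b_1$. Then
\begin{align*}
\LL(N_kq_kv_k)&=-2N_k(P_\NR b_1)v_k+N_kq_k\LL v_k\\
&\quad+N_k(i\dt q_k-2iA\cdot\nabla q_k)v_k+2N_k\nabla_{x'}q_k\cdot\nabla_{x'}v_k.
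\end{align*}
By \eqref{b}, the definition of $\NR$, Lemma~\ref{LEM:res}, and $N_k\eps\le h^{-1/4}$, we have
\[
\|q_k\|_{H^{1+\nu}}+\|\dt q_k\|_{L^2}\les N_k^{-\frac1{40}}\eps,\qquad\|N_kq_k\|_{L^\infty}\les h^{-\frac14}N_k^{-\frac1{90}}.
\]
Since $N_k\ge\Lambda_k^{1000}$, all terms after the first are $O(h\eps)$ in $L^1L^2$. Also, $\|N_kq_kv_k\|_{L^2}\les h\eps$.

\smallskip
Thus $\|\LL((1+N_kq_k)v_k)\|_{L^1L^2}\les h^{1/4}\eps$ for every $k$. The difference $u-\sum(1+N_kq_k)v_k$ belongs to $L^\infty H^1\cap W^{1,\infty}H^{-1}$, so the $L^2$ energy inequality for $\LL$ applies to it. There are $O(\log h^{-1})$ levels. The initial value of the difference consists of the omitted levels, and has norm $O(h^{1/4}\eps+N_{j+2}^{-1})$. With $v=\sum v_k$, we conclude that
\begin{equation}\label{err}
\|u-v\|_{L^\infty L^2}\les\eps'.
\end{equation}

\medskip\noindent
\textbf{Step 4: the new family.}
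Let $J_k'=J(v_k,A^\na)$ and $\rho_k'=|v_k|^2$. Then
\begin{equation}\label{Jnew}
J_{k,1}'=2c_k^2N_k^{-2}(N_k-A_1^\na)|\zeta_kw_k|^2,
\end{equation}
while $J'_{k,2}$, $J'_{k,3}$, and $\rho'_k$ are $O(N_k^{-2}\Lambda_k^{m+2})$ in $H^m$. By \eqref{small} and \eqref{low}, this family is admissible. The $v_k$ have disjoint supports, so $\sum J_k'=J(v,A^\na)$ and $\sum\rho_k'=|v|^2$. With $e=u-v$, the difference $\frac12(J(u,A)-J(v,A^\na))$ equals
\[
\nabla\Im(\bar ve)+\Im(\bar e\nabla u-e\nabla\bar v)-(A-A^\na)|u|^2-A^\na(|u|^2-|v|^2).
\]
Since $\|v\|_{H^1}\les1$, it follows from \eqref{b} and \eqref{err} that the new family has accuracy $\eps'$.
\end{proof}

After $O(P)$ applications of Lemma~\ref{LEM:iter}, we reach $\eps=N_{j+2}^{-1}$. We run the construction once more and keep its notation. Now every level $k\le j+1$ is present, and \eqref{err} holds with $\eps'=N_{j+2}^{-1}$. Both $\sum J_{l,1}$ and $\sum J_{l,1}'$ are within $O(N_{j+2}^{-1})$ of $J_1(u,A)^\flat$ in $L^1$. The slabs are disjoint, so the same bound holds for $\sum_l\|J_{l,1}-J'_{l,1}\|_{L^1}$. By \eqref{Jnew}, for $k\in\{j,j+1\}$ we obtain
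\begin{equation}\label{W}
-\Box\WW_k=4\sum_{l=k}^{j+1}\frac{N_k}{N_l}c_l^2|\zeta_lw_l|^2+O_{L^\infty L^1}\Big(\frac{N_k}{N_{j+2}}\Big).
\end{equation}
Moreover, $X_k=\frac\sigma2+O(h^2)$ and $N_k/(c_k\alpha_kN_{j+2})=o(1)$. Hence \eqref{err} gives
\begin{equation}\label{p}
p_k^{1/2}=\alpha_k^{-1}|\langle w_k(2t_k),\Phi_{k,1}\rangle|+o(1),\qquad k\in\{j,j+1\}.
\end{equation}

\subsection{Dynamics of one packet}
Let $k\in\{j,j+1\}$. We omit this subscript where possible. With $W=\wt\zeta\WW$, equation \eqref{wk} reads
\[
i\dt w=\Big(H+W+Z-\wt\zeta\sum_l\frac{N_k}{N_l}K_lf_l(t+\tfrac s2)Y\Big)w,
\]
where the sum runs over the $O(1)$ levels $j\le l\le n$ with $t_l\ge h^{6/5}$. By \eqref{rk} and \eqref{BQ}, $Z-2iB\partial_y$ is multiplication by a function of size $O(h^{-3/5}+h^{-2}\mathbf 1_{|y|\ge1/2})$. By \eqref{W} and Lemma~\ref{LEM:wave}\,(ii),
\begin{equation}\label{W2}
\|\Box\WW\|_{L^1}\les1,\qquad\|W\|_{L^2}+\|\dt\WW\|_{H^{-1}}\les h^{\frac34}.
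\end{equation}
Since $\ell_k\le h^{1/2}d_l$, each pulse of level $l$ acts during a time interval of length $O(d_l)$. We call these intervals \emph{windows}. They are disjoint, and those of level $l$ lie in $[t_l,2t_l]$.

\begin{lemma}\label{LEM:dyn}
Let $\mathcal S(t,t')$ be the unitary propagator of \eqref{wk}, and let $\mu\in\{0,1,2\}$.

\noindent\textup{(i)} We have $\beta_\mu(t):=\int W\Phi_\mu^2=O(hK)$. If $(t',t)$ meets no window, then
\[ \mathcal S(t,t')\Phi_\mu=e^{-i\int_{t'}^t(E_\mu+\beta_\mu)}\Phi_\mu+O_{L^2}(h^{\frac15}). \]
\textup{(ii)} If $[t',t]$ lies in a window of level $l\ge k$, then
\[
\mathcal S(t,t')\Phi_\mu=e^{-iE_0(t-t')}e^{i\gamma KY}\Phi_\mu+O_{L^2}(h^{\frac15}),\qquad\gamma=\frac{N_kK_l}{N_lK_k}\int_{t'}^tf_l.
\]
\end{lemma}

\begin{proof}
(i) Let $\wt W=\int W\psi^2d\sigma=\sum_\eta\wt W_\eta(t)e^{i\eta y}$. By Lemma~\ref{LEM:wave}\,(iii),
\begin{equation}\label{Weta}
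|\wt W_\eta|\les h,\qquad\|\dt\wt W_\eta\|_{L^1_t}\les h(1+h|\eta|)^{\frac12}.
\end{equation}
This gives $\beta_\mu=O(hK)$. Let $g\perp\Phi_\mu$ solve $(H-E_\mu)g=-(W-\beta_\mu)\Phi_\mu$. Up to a phase, the function $e^{-i\int(E_\mu+\beta_\mu)}(\Phi_\mu+g)$ solves the equation with the error
\begin{equation}\label{resid}
i\dt g+(\beta_\mu-W)g-Z(\Phi_\mu+g).
\end{equation}
Write $g=\psi(\sigma)g_0(t,y)+g_1$, where $g_1$ is orthogonal to $\psi$ for each $y$.

On the orthogonal complement of $\psi$, the operator $H-E_\mu$ is comparable to $H+\kappa^2$. The kernel of $(H+\kappa^2)^{-1}$ is dominated by that of $(-\Delta+\kappa^2)^{-1}$. Moreover, $|\Phi_\mu|+\kappa^{-1}|\nabla(\wt\zeta\Phi_\mu)|\les(\kappa K)^{1/2}$. Using \eqref{W2}, and duality for the last term, we get
\[
\kappa\|g_1\|_{L^2}+\|\nabla g_1\|_{L^2}+\|g_1\|_{L^\infty}+\|\dt g_1\|_{L^2}\les\kappa^{-1}(\kappa K)^{\frac12}\les h^2.
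\]

Next, $g_0=-\mathcal G(\wt W\chi_\mu)$, where $\mathcal G$ is the reduced resolvent of $H^y$ at the eigenvalue of $\chi_\mu$. It satisfies $\|\partial_y^m\mathcal G\|_{L^2\to L^2}\les K^{m-2}$ for $m\le2$. By duality and two integrations by parts, $\|\mathcal G(e^{i\eta y}\chi_\mu)\|_{L^2}\les(K^2+\eta^2)^{-1}$. Summing in $\eta$ with \eqref{Weta}, we obtain
\[ \|g_0\|_{L^2}\les hK^{-1},\qquad\|\dt g_0\|_{L^1L^2}\les h^{\frac32}K^{-\frac12}. \]
The Fourier coefficients of $\wt W\chi_\mu$ are $O(hK^{1/2})$. Hence $\|\partial_yg_0\|_{L^2}\les\|(K^2-\partial_y^2)^{-1/2}(\wt W\chi_\mu)\|_{L^2}\les h$, and therefore $\|g_0\|_{L^\infty}\les hK^{-1/2}$.

Altogether, $\|g\|_{L^2}\les hK^{-1}$ and $\|g\|_{L^\infty}\les h(\kappa/K)^{1/2}\les h^{-3/2}$. By \eqref{W2},
\[ \|Wg\|_{L^1L^2}\les h\cdot h^{\frac34}\cdot h^{-\frac32}=h^{\frac14}. \]
The other terms of \eqref{resid} are $O(h^{2/5})$ in $L^1L^2$. Duhamel's formula proves (i).

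(ii) Insert the stated main term into the equation, noting that $|\gamma|\les1$. The operators $H-E_0$, $W$, and $Z$ produce errors $O(K^2+h^{3/4}(\kappa K)^{1/2})$ in $L^2$, over a time $O(h^5)$. Replacing $\wt\zeta f_l(t+\frac s2)$ by $f_l(t)$ costs $O(\ell_k/d_l)+O(h^\infty)$ in $L^1L^2$. The total error is $O(h^{1/2})$.
\end{proof}

Up to $O(h^\infty)$, the function $KY\chi_\mu$ is a combination of $\chi_{\mu\pm1}$, and $KY\chi_0=\chi_1/\sqrt2$. We expand $e^{i\gamma KY}$ in Lemma~\ref{LEM:dyn} and propagate the remainders by unitarity. For $k=j$ and $t\le2t_j$, and for $k=j+1$ and $t\le t_j$, this gives
\begin{equation}\label{modes}
w_k=\sum_{\mu=0}^2z_{k,\mu}(t)\Phi_{k,\mu}+O_{L^2}(\gamma_*^3+h^{\frac15}),\qquad|z_{k,\mu}|\les\gamma_*^\mu.
\end{equation}
Here $\gamma_*$ is the sum of $\alpha_lN_kK_l/(N_lK_k)$ over the windows met so far. Between windows, $i\dt z_{k,\mu}=(E_\mu+\beta_\mu)z_{k,\mu}$. We always have $\gamma_*\les\alpha_k$, and $\gamma_*\les R^{-1}$ when $k=j$ and $t\le t_j$.

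If $j+1=n$, then level $n$ meets a single pulse before time $t_j$, with $\gamma=2\iota\alpha_n$. By \eqref{p}, $p_n=2\iota+o(1)$. This is the second claim in \eqref{rec}.

\subsection{Transfer from level $j+1$ to level $j$}
From now on $K=K_j$, and $\beta_\mu$ refers to level $j$. The two pulses of level $j$ have $\gamma=\pm\alpha_j$. Let
\[ \Theta=\int(E_{j,1}-E_{j,0}+\beta_1-\beta_0)\,dt, \]
where the integral is over the interval between their windows. After the first pulse, $z_{j,1}=\frac{i\alpha_j}{\sqrt2}z_{j,0}+O(\alpha_j^2)$. After the second, $z_{j,1}=\frac{i\alpha_j}{\sqrt2}(e^{-i\Theta}-1)z_{j,0}+O(\alpha_j^2)$. By \eqref{p},
\begin{equation}\label{pj}
p_j=1-\cos\Theta+o(1).
\end{equation}

It remains to compute $\beta_1-\beta_0=\int\WW_j\wt\zeta_j\psi_j^2D_j$ from \eqref{W} and \eqref{KG}. The Fourier coefficients of $D_j$ satisfy $\sum_\eta|\eta|^m|D_{j,\eta}|\les K^{m+1}$. Hence the error term in \eqref{W} contributes $O(hKR^{-2})$.

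The main sources are supported in $S_j\cup S_{j+1}$, so $z\les\ell_j$ in \eqref{KG}. The Bessel factor is then $1+O(\eta^2\ell_jh)$, and the upper limit $2(t-t')$ matters only when $t-t'\les\ell_j$. Both corrections contribute $O(h^2K)$. For $t_j\le t\le t_j+2\tau_j$, the times $t'\ge t_j$ contribute $O(\tau_jK)=O(hKR^{-2})$. Let $\Xi(\sigma)=\int_{-\infty}^\sigma\psi_j^2$, which equals $1+O(h^\infty)$ on $S_{j+1}$. For these $t$, using also \eqref{tail}, we obtain
\begin{equation}\label{beta}
\beta_1-\beta_0=-2c_j^2\int_0^{t_j}\!\!\int|w_j|^2\,\Xi D_j-\gf_j\int_0^{t_j}\!\!\int|w_{j+1}|^2D_j+O(hKR^{-2}).
\end{equation}

We insert \eqref{modes} into \eqref{beta}. Recall that $\|w_k\|_{L^2}=1+O(h^\infty)$, that $|D_j|\les K$, and that $D_j$ is even. In particular, cross terms between modes of opposite parity vanish. Since $\int\psi_j^2\,\Xi=\frac12$, we have for $t\le t_j$
\[ \int|w_j|^2\,\Xi D_j=\frac12\int\chi_{j,0}^2D_j\,dy+O(KR^{-2}). \]
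Writing $z_\mu=z_{j+1,\mu}$, we also have
\begin{align*}
\int|w_{j+1}|^2D_j&=\int\chi_{j+1,0}^2D_j\,dy+|z_1|^2\Gamma_j\\
&\quad+2\operatorname{Re}(z_0\bar z_2)\int\chi_{j+1,0}\chi_{j+1,2}D_j\,dy+O(K\alpha_{j+1}^3).
\end{align*}
Between windows, $\dt(z_0\bar z_2)=i(E_{j+1,2}-E_{j+1,0})z_0\bar z_2+O(hK_{j+1})$, and the windows have total length $O(h^5)$. Hence $\int_0^{t_j}z_0\bar z_2\,dt=O(h^2)$. By \eqref{p}, $|z_1|^2=\alpha_{j+1}^2(p_{j+1}+o(1))$ on $[2t_{j+1},t_j]$. On the remaining interval, whose length is $o(t_j)$, we have $|z_1|\les\alpha_{j+1}$. Therefore
\[
\int_0^{t_j}\!\!\int|w_{j+1}|^2D_j=t_j\int\chi_{j+1,0}^2D_j\,dy+t_j\Gamma_j\alpha_{j+1}^2(p_{j+1}+o(1))+O(hK\alpha_{j+1}^3).
\]

The interval between the two windows has length $\tau_j+O(h^5)$, and $K^2h^5=o(1)$. By \eqref{omega}, we arrive at
\[
\Theta=\omega_j\tau_j-\gf_j\alpha_{j+1}^2\Gamma_jt_j\tau_j\,(p_{j+1}+o(1))+O\big(hK\tau_j(R^{-2}+\gf_j\alpha_{j+1}^3)\big)+o(1).
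\]
Here $hK\tau_j\sim R^{\frac{13}{10}+O(1/P)}$ and $\gf_j\alpha_{j+1}^3\sim R^{-\frac{14}{10}+O(1/P)}$, so the error is $o(1)$. By \eqref{tau}, $\Theta=-\frac\pi2p_{j+1}+o(1)$ modulo $2\pi$. With \eqref{pj}, this proves \eqref{rec}, and hence Proposition~\ref{PROP}.

\section{Non-uniqueness for the Maxwell--Schr\"odinger system}

We first show that the relevant weak solutions are strongly continuous. The space-time bounds below follow the method of Koch and Tzvetkov \cite{KT}, as applied to \eqref{MS} in \cite{NW}.

\begin{lemma}\label{LEM:cons}
A weak solution on $[0,1]$ with $(A_0,A_1)\in H^2\times H^1$ belongs to $C([0,1];\HH)$ and conserves the charge and the energy.
\end{lemma}

\begin{proof}
The charge is conserved because $u\in L^\infty H^1\cap W^{1,\infty}H^{-1}$. Let $\mathcal M(t)=-\Delta_A+\phi$. Suppose that $v$ is bounded in $L^\infty H^1$ and that $(i\dt-\mathcal M)v$ is bounded in $L^\infty L^2$. By Lemma~\ref{LEM:weak}\,(iii), $(i\dt+\Delta)v$ is bounded in $L^2H^{-\nu}$ for each $\nu>0$. We use the estimate of Burq, G\'erard, and Tzvetkov \cite{BGT}:
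\[ \|e^{it\Delta}P_\lambda f\|_{L^2(I;L^6(\T^3))}\les\|f\|_{L^2}\qquad\text{for }|I|\le\lambda^{-1}. \]
Summation over such intervals gives $\|P_\lambda v\|_{L^2L^6}\les\lambda^{-1/2+\nu}$. Since $\PP(\bar v_1\nabla v_2)=-\PP(v_2\nabla\bar v_1)$, the derivative in the current can be placed on the factor of lower frequency. Also, $A|v|^2$ is bounded in $W^{1,6/5}$. Hence
\begin{equation}\label{Jv}
\|P_\lambda\PP J(v,A)\|_{L^2L^{3/2}}\les\lambda^{-\frac12+\nu}.
\end{equation}
Taking $v=u$ and $(q,r)=(6,3)$ in the wave Strichartz estimates, we get
\[ \|P_\lambda\nabla_{t,x}A\|_{L^\infty L^2}+\lambda^{-\frac13}\|P_\lambda\dt A\|_{L^6L^3}\les\lambda^{-\frac16+\nu}. \]
Thus $(A,\dt A)\in C([0,1];H^1\times L^2)$. Moreover, the terms of the series
\[ \mathcal I(v)=\sum_\lambda\int_0^t\langle\dt A,P_\lambda\PP J(v,A)\rangle\,dt' \]
are $O(\lambda^{-1/3+2\nu})$, and the increment of $\frac12\|\nabla_{t,x}A\|_{L^2}^2$ over $[0,t]$ equals $\mathcal I(u)$.

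The operator $\mathcal M$ has domain $H^2$ and form domain $H^1$, uniformly in $t$. For large $m$, let $\mathcal T_m=(1+m^{-2}\mathcal M)^{-1}$ and $u_m=\mathcal T_mu$. Then $u_m$ is bounded in $H^1$, converges to $u$ in $H^1$ for each $t$, and satisfies $\|u_m\|_{H^2}\les m$. We have
\[ (i\dt-\mathcal M)u_m=-im^{-2}\mathcal T_m(\dt\mathcal M)u_m. \]
This is bounded in $L^2$, since $\dt\mathcal M$ maps $H^2$ to $H^{-1}$ and $\|\mathcal T_m\|_{H^{-1}\to L^2}\les m$. Hence \eqref{Jv} holds for $v=u_m$, uniformly in $m$. Differentiating $\langle\mathcal Mu_m,u\rangle=m^2\langle(1-\mathcal T_m)u,u\rangle$ in time, we find
\[ \langle\mathcal Mu_m,u\rangle\Big|_0^t=-\mathcal I(u_m)+\int_0^t\langle\dt\phi,|u_m|^2\rangle\,dt'. \]
Here $\dt\phi=\Delta^{-1}\operatorname{div}J\in L^\infty L^3$. Letting $m\to\infty$, we obtain the conservation of energy by dominated convergence. It follows that $\|u(t)\|_{H^1}$ is continuous. Since $u$ is weakly continuous, $u\in C([0,1];H^1)$.
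\end{proof}

\begin{proof}[Proof of Theorem \ref{THM}]
By Lemma~\ref{LEM:weak}, the data $U^{n,\iota}$ have weak solutions on $[0,1]$ of a common size $E$. For each $\iota$, a subsequence converges to a weak solution $(u^\iota,A^\iota)$ with data $U_0$. Letting $n\to\infty$ in \eqref{bit}, we obtain
\[
|\langle u^0(2t_j),\Psi_j\rangle|^2\le\tfrac1{10},\qquad|\langle u^1(2t_j),\Psi_j\rangle|^2\ge\tfrac{19}{10}
\]
for every $j\ge j_0$. Since $t_j\to0$, the two solutions differ on every interval $[0,T]$. By Lemma~\ref{LEM:cons}, they are continuous in $\HH$ and conserve the charge and the energy.

For the last assertion, interlace the sequences $U^{n,0}$ and $U^{n,1}$. If corresponding solutions converged in $C([0,T];\HH)$, they would have a common size, and $|\langle u(2t_j),\Psi_j\rangle|^2$ would converge for each large $j$. This contradicts \eqref{bit}.
\end{proof}

\end{document}
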